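# The universal coarsening law of the one-dimensional Allen–Cahn equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $u_t=u_{xx}+\frac12(u-u^3)$ on the line, started from symmetric random fluctuations about the unstable state. We prove that the zero set of $u(t,\cdot)$, divided by $\log t$, converges in law to the explicit renewal process predicted by Nagai and Kawasaki and by Bray, Derrida and Godrèche. Convergence to this law was previously proved only for reduced models. We also prove universality for the reduced model without assuming renewal initial data.

## 1. Introduction

Solutions of

$$u_t=u_{xx}+f(u),\qquad f(u)=\tfrac12(u-u^3),\qquad x\in\mathbb R,\tag{1.1}$$

form domains where $u\approx\pm1$, separated by kinks of shape $\pm H$, where $H(x)=\tanh(x/2)$. A domain of length $\ell$ collapses in a time of order $e^\ell$. This suggests a *reduced model*: repeatedly merge the shortest domain with its two neighbours.

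On this basis Nagai and Kawasaki [NK], Bray, Derrida and Godrèche [BDG], and Rutenberg and Bray [RB] predicted that domain lengths at time $t$, divided by $\log t$, have the law $\mu_*$ on $[1,\infty)$ given by

$$\int e^{-sx}\mu_*(dx)=\tanh\big(\tfrac12E_1(s)\big),\qquad E_1(s)=\int_1^\infty\frac{e^{-sx}}x\,dx.\tag{1.2}$$

Its mean is $2e^\gamma$, where $\gamma$ is Euler's constant.

**Previous results.** The motion and annihilation of finitely many kinks are well understood [CP1, FH, C, OR]. Eckmann and Rougemont [ER] treated infinitely many kinks and constructed solutions that coarsen forever. They left open the construction of a set of such data of positive measure.

The mean-field equation of the reduced model was studied by Carr and Pego [CP2]. Its convergence to (1.2) was proved by Gallay and Mielke [GM]; see also [MNP]. For the reduced model as a spatial process, Faggionato, Roberto and Toninelli [FRT], building on [FMRT], proved convergence to (1.2) from renewal initial data.

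These convergence results rely on exact independence of the domain lengths, which (1.1) does not have. To my knowledge, no scaling limit as $t\to\infty$ had been proved for (1.1) with random data.

**Results.** Let $\Pi$ be the stationary renewal process with gap law $\mu_*$. Let $\sigma_*$ be the $\pm1$-valued function that changes sign at the points of $\Pi$, with an independent fair overall sign. We take

$$u(0,x)=\sum_{k\in\mathbb Z}\xi_k\,\chi(x-k).\tag{1.3}$$

The $\xi_k$ are i.i.d. and symmetric, with a density of bounded variation and compact support in $(-\frac14,\frac14)$. The function $\chi\ge0$ is measurable and compactly supported, and $c\le\sum_k\chi(x-k)\le1$ for some $c>0$. For example, $u(0,\cdot)$ may take independent uniform values in $[-\frac15,\frac15]$ on the unit intervals.

**Theorem 1.** *Let $u$ solve (1.1), (1.3), and put $U_t(x)=u(t,x\log t)$. As $t\to\infty$,*

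$$\big(\{x:U_t(x)=0\},\ U_t\big)\ \Longrightarrow\ (\Pi,\sigma_*),$$

*for the vague topology on point sets and the $L^1_{\rm loc}$ topology on functions. Moreover, if $\varrho$ is the Dickman function, then*

$$\mathbb E\big[u(t,0)\,u(t,x\log t)\big]\to e^{-\gamma}\int_{|x|}^\infty\varrho(y)\,dy .$$

The equation and the law of the data are fixed, and $t\to\infty$ is the only limit. I do not treat other potentials or data of arbitrary amplitude. The bound $\frac14$ is used to obtain (3.2).

The second theorem concerns the reduced model. A *configuration* is a right-continuous $\sigma:\mathbb R\to\{\pm1\}$ whose set of jumps, called *walls*, is locally finite. A random configuration is *$\varepsilon$-local* if:

- its law is invariant under $\sigma\mapsto-\sigma$ and under translations by $\varepsilon\mathbb Z$;
- for every $x$, its restrictions to $(-\infty,x]$ and $[x+\varepsilon,\infty)$ are independent.

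Let $S_\ell$ be the set of walls left when the reduced model, with ties broken at random, has removed all domains shorter than $\ell$.

**Theorem 2.** *For an $\varepsilon$-local configuration, $S_\ell$ is almost surely well defined. Along any sequence of $\varepsilon$-local configurations with $\varepsilon\to0$, $S_1\Rightarrow\Pi$. In particular, $S_\ell/\ell\Rightarrow\Pi$ as $\ell\to\infty$ for every fixed $1$-local configuration.*

For walls in $\mathbb Z$ this is the hierarchical coalescence process of [FRT, §2.4.3]. Here the renewal property is a conclusion rather than a hypothesis.

**Plan.** Section 2 proves Theorem 2. Section 3 uses two entropy identities to show that surviving kinks are well separated and hardly move, whatever collisions occur around them. Section 4 shows that the solution at time $e^L$ essentially depends only on data within distance $L^{1+o(1)}$. Section 5 uses this to exclude near-ties between domain lengths and to apply Theorem 2.

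We use the comparison principle, standard parabolic regularity, and two further facts.

- *Harris's inequality* [H]: increasing events of independent variables are positively correlated.
- *The Sturm property* [A]: for $v_t=v_{xx}+b(t,x)v$ with $b$ bounded, the number of zeros in an interval does not increase while $v$ stays nonzero at its ends.

Constants $c,C>0$ may change from line to line.

## 2. The reduced model

### 2.1 Separation

The *type* of a wall $x$ is $\sigma(x)$, so types alternate. Give each pair of walls an independent uniform mark in $[0,1]$. The *rank* of the pair is (distance, mark), ordered lexicographically.

Given a finite set $X$ of walls and a threshold rank $a$, repeatedly match and delete the pair of lowest rank, as long as that rank is below $a$. Write $S(X)=S_a(X)$ for the set of survivors. *Time $\ell$* means the threshold $(\ell,0)$.

Consider matchings whose pairs have rank below $a$. A pair of rank below $a$ is *unstable* if each of its points is either unmatched or matched at a higher rank. Our matching is the unique one with no unstable pair: the lowest pair must be matched, and one proceeds by induction (compare [HPPS]).

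Call $x\in X$ *left-safe* if $x\in S(X_{\le x})$, and *right-safe* if $x\in S(X_{\ge x})$. The next lemma is a form of the separation effect of [FMRT].

**Lemma 2.1.** *A wall survives if and only if it is both left-safe and right-safe. If $x$ is left-safe, then*

$$S(X)=\big(S(X_{\le x})\setminus\{x\}\big)\cup S(X_{\ge x}).\tag{2.1}$$

*The mirror statement holds for right-safe walls.*

*Proof.* If $x$ survives, stability forbids a matched pair straddling $x$. The restrictions of the matching to the two sides are then stable, so $x$ is safe on both sides.

If $x$ is left-safe, take the union of the matchings of $X_{\le x}$ and $X_{\ge x}$. An unstable pair $y<z$ would have to satisfy $y<x<z$. But then $\{y,x\}$ would be unstable in $X_{\le x}$. This proves (2.1), and with it the converse implication. ∎

A *bridge* is a pair $x<y$ whose points both survive in $X\cap[x,y]$. Lemma 2.1 has three consequences.

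**(S1)** If $x<y$ is a bridge, then $x$ is right-safe and $y$ is left-safe, whatever lies outside $[x,y]$. So the survivors between two bridges do not depend on anything beyond those bridges.

**(S2)** If $x<y$ are right-safe and of opposite types, there is a survivor in $(x,y]$. Indeed, $S(X\cap[x,y])$ contains $x$, has even cardinality, and agrees with $S(X)$ on $(x,y]$.

**(S3)** If $x<y$ are consecutive left-safe walls, then $x$ survives exactly when their types differ. Indeed, $S(X\cap[x,y])$ is $\{y\}$ or $\{x,y\}$, according to parity.

### 2.2 Two uniform estimates

From now on $\sigma$ is $\varepsilon$-local. The constants in this section are absolute.

**Lemma 2.2.** *If $\ell\ge\varepsilon$, any interval of length $30\ell$ contains a time-$\ell$ bridge with probability at least $c$.*

*Proof.* After increasing $\ell$ by a factor of at most $2$, we may assume $\ell\in\varepsilon\mathbb Z$ and look for a bridge in $[-6\ell,8\ell]$.

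Call $x<y$ an *arc* if $x$ and $y$ are matched to each other when $X\cap[x,y]$ is run with no threshold. An arc of rank at least $a$ is a bridge at threshold $a$. By Lemma 2.1, consecutive survivors at threshold $a$ form such an arc.

Let $E(a)$ be the event that some arc has left end in $(0,\ell]$, length less than $\ell$, and rank at least $a$. We claim that $a$ can be chosen so that:

- $\mathbb P(E(a))\le\frac14$;
- with probability at least $\frac18$, the interval $(0,2\ell]$ contains a threshold-$a$ bridge whose left end has a prescribed type.

If the minimal threshold satisfies the first condition, take it. Every pair is then a bridge, and the second condition holds because $\sigma(0),\sigma(\ell),\sigma(2\ell)$ are independent fair signs. Otherwise, since the marks have no atoms, we can choose $a$ with $\mathbb P(E(a))=\frac14$. The second condition then follows by sign symmetry.

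Consider the five independent blocks $(3j\ell,(3j+2)\ell]$, $|j|\le2$. With probability at least $\frac34 8^{-4}$, the event $E(a)$ fails, the two left blocks contain bridges with left ends of opposite types, and so do the two right blocks.

By (S1) and (S2), the system $X\cap(-6\ell,8\ell]$ then has survivors at threshold $a$ on both sides of $\ell$. The consecutive survivors $x\le\ell<y$ form an arc of rank at least $a$. Since $E(a)$ fails, its length is at least $\ell$. It is therefore a time-$\ell$ bridge. ∎

By independence, there are almost surely bridges arbitrarily far out in both directions. By (S1), the survivors of finite truncations stabilise locally. This defines the model on the line and on half-lines, and Lemma 2.1 and (S1)–(S3) remain valid.

By symmetry, independence and (S2), an interval of length $K\ell$ misses $S_\ell$ with probability at most

$$Ce^{-cK}\qquad(\ell\ge\varepsilon).\tag{2.2}$$

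This holds whatever the configuration outside the interval. For now we fix the time to be $1$.

**Lemma 2.3.** *Let $\theta\ge\varepsilon$. With probability at least $1-C\theta^c$, no configuration agreeing with $\sigma$ on $[0,\infty)$ has a right-safe wall in $[-\theta,0]$. On this event, all such configurations that equal a given constant $b$ on $(-\infty,-\theta)$ have the same survivors.*

*Proof.* Fix a type and a scale $\ell=1000^{-j}\in[1000\theta,1]$. By Lemma 2.2, symmetry and stationarity, with probability at least $c$ there is a time-$\ell$ bridge of length at most $30\ell$ whose left end has this type and lies in $[\ell/4,\ell/2]$. These events are independent for different $j$. So both types occur, except with probability $C\theta^c$.

Given a wall $x\in[-\theta,0]$, choose such a left end $y$ of the opposite type. The walls in $[x,y]$ are even in number and span less than $\ell$, so as an isolated system they all die by time $\ell$. By the mirror form of (2.1) at $y$, the wall $x$ is not right-safe.

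For the second claim, let $y$ be the first positive right-safe wall. The survivors beyond $y$ depend only on $X_{\ge y}$, and no wall before $y$ survives. By parity, $y$ survives exactly when its type is $-b$. ∎

### 2.3 Proof of Theorem 2

The sets $S_1$ are $1$-separated, hence tight. Any subsequential limit $\Pi_1$ is stationary, and is nonempty by (2.2).

**Step 1: the limit is a renewal process.** The argument is modelled on the excursion analysis of Brownian extrema [NP].

Replace $\sigma$ on $(-\infty,0)$ by a constant $b$. Let $A$ be the first survivor of this configuration and $A+B$ the next left-safe wall. The law of $(A,B)$ does not depend on $b$, and it is tight by (2.2). Pass to a subsequence along which it converges.

Let $\mathcal F_x$ be generated by $\sigma$ and the marks on $(-\infty,x]$. Let $D$ be a stopping time whose value is a left-safe wall. Let $D+A_D$ be the first survivor in $[D,\infty)$, and $D+A_D+B_D$ the next left-safe wall. We claim:

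> (R) Up to an error tending to $0$ in probability, $(A_D,B_D)$ equals a copy of $(A,B)$ independent of $\mathcal F_D$.

By (2.1), we may compute $(A_D,B_D)$ after replacing $\sigma$ to the left of $D$ by the constant $\sigma(D-)$. Let $D'$ be the first point of $\varepsilon\mathbb Z$ in $[D+\varepsilon,\infty)$. Given $\mathcal F_D$, the configuration to the right of $D'$ is a fresh copy of $\sigma|_{[0,\infty)}$. By Lemma 2.3, extending the constant up to $D'$ changes the survivors with probability at most $C\varepsilon^c$. If they are unchanged, so are the left-safe walls after the first survivor, by (2.1). This proves (R).

Let $\tau_1<\tau_2<\cdots$ be the positive left-safe walls whose type differs from that of the preceding left-safe wall. These are stopping times. Put $(A_i,B_i)=(A_{\tau_i},B_{\tau_i})$. By (S3), $\tau_{i+1}=\tau_i+A_i+B_i$, the pair $(A_i,B_i)$ is $\mathcal F_{\tau_{i+1}}$-measurable, and the survivors in $[\tau_1,\infty)$ are the points $\tau_i+A_i$. By (R), the pairs $(A_i,B_i)$ are asymptotically i.i.d.

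Now let $D$ be the first left-safe wall in $[\tau_1+x,\infty)$. The event $\{A_1\ge x\}$ equals $\{\tau_2>D\}$, which lies in $\mathcal F_D$, and on it $B_1=B_D$. By (R), $A$ and $B$ are independent in the limit.

Hence the gaps $B_i+A_{i+1}$ are asymptotically i.i.d., with some law $\mu_1$. They are the successive gaps of $S_1$, starting from its first or second positive point. The Palm law of a stationary process is obtained by spatial averaging. So the law of large numbers shows that $\Pi_1$ is the stationary renewal process with gap law $\mu_1$.

**Step 2: $\mu_1$ has no atoms.** On the event of Lemma 2.3, parity and Lemma 2.1 show that $A$ is the first positive point of the set of right-safe walls of $\sigma$ of type $-b$. This set is $\varepsilon\mathbb Z$-stationary.

For $0<\theta\in\varepsilon\mathbb Z$, consider the event that the set misses $(0,x]$ and meets $(x,x+\theta]$. Its translates by $j\theta$, $0\le j\le x/\theta$, are disjoint. So its probability is at most $\theta/x$. Also $\mathbb P(A\le\theta)\le C\theta^c$, by Lemma 2.3 translated to $\theta$. Thus the limit law of $A$ has no atoms, and neither does $\mu_1$.

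**Step 3: identification.** Take a further subsequence along which Steps 1 and 2 apply jointly at all times $\ell=1/j$. We obtain stationary renewal processes $\Pi_\ell$ with atomless gap laws $\mu_\ell$. Write $G_\ell$ for the Laplace transform of $\mu_\ell$.

Almost surely, the distances between points of $\Pi_\ell$ are distinct and different from $1$. Between two points of $S_1$, the set $S_1$ is obtained from $S_\ell$ by the finite algorithm, which is continuous at such configurations. Therefore $\Pi_1=S_1(\Pi_\ell)$.

We now derive the linearising identity of [GM, FRT] by a cyclic argument of Spitzer's type. Let $0=x_0<x_1<\cdots$ have i.i.d. gaps of law $\mu_\ell$. By Lemma 2.1 and independence,

$$G_1(s)^j=\sum_k\mathbb E\big[e^{-sx_k};\ S_1(\{x_0,\dots,x_k\})\text{ consists of }x_0,\ x_k\text{ and }j-1\text{ other points}\big].$$

Indeed, for $j=1$ the probabilities of being safe from the two outer sides cancel when we condition on the survival of $x_0$. General $j$ follows by concatenation.

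Take $j$ odd, so that $k$ is odd. Identify $x_0$ with $x_k$, and run the model on the resulting circle until all gaps are at least $1$ or one wall remains. The two evolutions agree as long as $x_0$ is present. So the event above says that $x_k\ge1$, that exactly $j$ walls survive on the circle, and that $x_0$ is one of them. By cyclic symmetry, the last condition contributes a factor $j/k$. Divide by $j$ and sum over odd $j$:

$$\operatorname{artanh}G_1(s)=\int_{[1,\infty)}e^{-sx}\,\nu_\ell(dx),\qquad \nu_\ell=\sum_{k\text{ odd}}\frac{\mu_\ell^{*k}}k .$$

The measure $x\,\nu_\ell(dx)$ has Laplace transform $-G_\ell'/(1-G_\ell^2)$. Let $m_\ell$ be the mean of $\mu_\ell$. Then $-G_\ell'(s)/m_\ell$ is the Laplace transform of the gap of $\Pi_\ell$ containing $0$, and $(1-G_\ell(s))/(sm_\ell)$ is that of the first positive point. By (2.2), both tend to $1$ as $\ell\to0$, and so does $G_\ell(s)$.

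Thus $-G_\ell'/(1-G_\ell^2)\to1/(2s)$. By the continuity theorem, $e^{-sx}x\,\nu_\ell(dx)\to\frac12e^{-sx}dx$ weakly. Hence $\operatorname{artanh}G_1=\frac12E_1$, which is (1.2). ∎

## 3. Estimates for the equation

Let $L$ be a large integer, and set

$$W=L^3,\quad\delta=L^{-3},\quad\eta=L^{-20},\quad r=\lceil(\log L)^{4/3}\rceil,\quad n_0=\lceil(\log L)^{3/4}\rceil,\quad n_1=100r.$$

From now on, $u$ is the solution whose coefficients are the $W$-periodic extension of $(\xi_k)_{-W/2\le k<W/2}$. Spatial integrals are over the circle $\mathbb R/W\mathbb Z$ unless stated otherwise. Constants do not depend on $L$. All solutions below take values in $[-1,1]$, so their derivatives are uniformly bounded for $t\ge1$.

### 3.1 Basic identities

Put

$$\varphi=\varphi(u)=\tfrac12(1-u^2),\qquad\alpha=\varphi-u_x,\qquad\beta=\varphi+u_x,\qquad z=H^{-1}(u).$$

Note that $f=u\varphi$, $f'=\varphi-u^2=3\varphi-1$, $H'=\varphi(H)$ and $z_x=u_x/\varphi$. Direct computation gives

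$$\begin{gathered}
\alpha_t=\alpha_{xx}-(u_x+u^2)\alpha,\qquad\beta_t=\beta_{xx}+(u_x-u^2)\beta,\qquad z_t=z_{xx}+u(1-z_x^2),\\
u_t=\beta_x+u\beta,\qquad(\beta^2)_t=2(\beta u_t)_x-2u_t^2 .
\end{gathered}\tag{3.1}$$

If $|u(0,\cdot)|\le\frac14$, then $|u(t,\cdot)|\le e^{t/2}/4$. At $t=1$ we thus have $\varphi>0.41$, and Duhamel's formula gives $|u_x|\le(1+\sqrt e)/(4\sqrt\pi)<0.38$. The maximum principle now yields Modica's inequality (compare [I]):

$$0<\alpha,\beta\le1,\qquad|z_x|<1\qquad(t\ge1).\tag{3.2}$$

The last identity in (3.1) gives $\int_1^\infty\!\int u_t^2\le W$.

Let $u^h$ be the solution obtained by adding $h$ to every coefficient. The density of $\xi_k$ has bounded variation, so this changes the law of the $W$ coefficients by at most $CW|h|$ in total variation. Hence

$$|\mathbb E(u^h-u)(t,x)|\le CW|h|.\tag{3.3}$$

Let $w$ be a constant multiple of $\partial_hu^h|_{h=0}$, with the constant chosen so that $w(1,\cdot)\ge1$. It solves $w_t=w_{xx}+f'(u)w$, and $\alpha,\beta$ are subsolutions of this equation. Together with (3.3), this gives

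$$w\ge\max(\alpha,\beta),\qquad\mathbb E\,w(t,x)\le CW\qquad(t\ge1).\tag{3.4}$$

Define $\mathcal L=\partial_t-\partial_x^2-2(\beta_x/\beta)\partial_x$. For any smooth $F$,

$$\mathcal L(F/\beta)=\beta^{-1}\big(F_t-F_{xx}-(u_x-u^2)F\big).\tag{3.5}$$

In particular, $\psi=\log(w/\beta)\ge0$ satisfies

$$\mathcal L\psi=\alpha+\psi_x^2.\tag{3.6}$$

### 3.2 Surviving kinks hardly move

**Lemma 3.1.** *Let $1\le s<t$ and $u(t,x_0)=0$. Put $\Lambda=\log W+\log\sup w(t,\cdot)$. There is a point $y$ within $C\Lambda$ of $x_0$ such that $\varphi(u(s,y))\ge1/24$.*

*Proof.* Replacing $u$ by $-u$ if necessary, assume $u_x(t,x_0)\ge0$. Then $\beta(t,\cdot)\ge\frac14$ on an interval of fixed length around $x_0$.

Let $\pi(t,\cdot)$ be a smooth probability density of fixed shape on this interval. For $\tau\le t$, solve backwards

$$-\pi_\tau=\big(\beta^2(\pi/\beta^2)_x\big)_x .$$

The solution remains a probability density. With $\langle F\rangle=\int F\pi$, we have $\frac d{d\tau}\langle F\rangle=\langle\mathcal LF\rangle$. All time integrals below are over $[s,t]$. By (3.6),

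$$\int\langle\alpha\rangle\,d\tau\le C\Lambda.$$

Put $\omega=u_t/\beta$, so that $\beta_x/\beta=\omega-u$, and let $h=\log(\pi/\beta^2)$. The last identity in (3.1) gives

$$\frac d{d\tau}\langle h\rangle=\langle h_x^2+2h_x\omega+2\omega^2\rangle\ge\langle\omega^2\rangle .$$

At time $t$ we have $\langle h\rangle\le C$. At time $s$, Jensen's inequality gives $\langle h\rangle\ge-\log\int\beta^2\ge-\log W$. Hence

$$\int\langle\omega^2\rangle\,d\tau\le C\Lambda .$$

Next let $p=\alpha/\varphi=1-z_x\in(0,2)$ and $J=\log(2\varphi/\beta)\ge0$. Then $J_x=up-\omega$, and (3.5) gives

$$\mathcal LJ=-z_x\alpha+J_x^2\ge-\alpha+J_x^2.$$

So $\int\langle J_x^2\rangle\,d\tau\le C\Lambda$. Since $p^2=u^2p^2+2\alpha p\le2J_x^2+2\omega^2+4\alpha$, we obtain

$$\int\langle p^2\rangle\,d\tau\le C\Lambda .$$

The function $Y=x-z$ satisfies $Y_x=p$ and $\mathcal LY=up^2-2\omega p$. Let $g$ be a smooth $W$-periodic function within $1$ of the circle distance to $x_0$, with $g\ge0$ and $|g'|,|g''|\le C$. Then $|\mathcal Lg(Y)|\le C(p^2+\omega^2)$. Thus $\langle g(Y)\rangle\le C\Lambda$ at time $s$.

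Finally, (3.5) gives $\mathcal L(1/\beta)=(u^2-u_x)/\beta\ge1/(2\beta)-1$. So the bound $\langle1/\beta\rangle\le4$ propagates backwards from time $t$.

By Markov's inequality, at time $s$ there is a point $y$ with $\beta\ge1/12$ and $g(Y)\le C\Lambda$. At this point $\varphi\ge1/24$, so $|Y-y|=|z|\le C$. ∎

### 3.3 Kinks are well separated

Define

$$Q_n(t,x)=(\varphi\alpha\beta)(t,x)+\int_{t-n}^tu_t(\tau,x)^2\,d\tau .$$

**Lemma 3.2.** *For each integer $n\ge2$ there is a deterministic $t_n\in[e^n,2e^n]$ such that*

$$\mathbb E\int_0^1Q_n(t_n,x)\,dx\le C(n+\log L)e^{-n}.$$

*Proof.* By (3.1) and (3.6),

$$\frac d{dt}\int\beta^2\psi=\int\Big[\alpha\beta^2+(\beta\psi_x-u_t)^2-u_t^2(1+2\psi)\Big].\tag{3.7}$$

Since $\beta\ge0$ and $\beta_{xx}$ is bounded, we have $\beta_x^2\le C\beta$, and hence $u_t^2\le C\beta$. Put $M=n+\log W$. The inequality $\psi\le M+e^{-M}w/\beta$ gives

$$u_t^2\psi\le Mu_t^2+Ce^{-M}w,\qquad\beta^2\psi\le M+e^{-M}w.$$

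Integrate (3.7) over $[e^n,2e^n]$, and use (3.4) and $\iint u_t^2\le W$. We get $\mathbb E\iint\alpha\beta^2\le CMW$. By symmetry, the same bound holds for $\alpha^2\beta$.

Since $\alpha\beta^2+\alpha^2\beta=2\varphi\alpha\beta$, it follows that $\mathbb E\int_{e^n}^{2e^n}\!\int Q_n\le CMW$. Now average in time and use invariance under integer translations. ∎

**Lemma 3.3.** *Let $n$ be large and let $I$ be an interval or the whole circle. Let $Q$ be the integral of $Q_n(t_n,\cdot)$ over the $2n$-neighbourhood of $I$. If $Q\le e^{-n/2}$, the following hold at time $t_n$.*

*(a) At any $x\in I$ with $\varphi\ge e^{-n/20}$, we have $|u_x|\ge\varphi/2$, and there is a zero of $u$ within $2\log(2/\varphi)$ of $x$.*

*(b) Each zero in $I$ is at distance at least $\min\{n,\log(1/Q)-\log n\}$ from all other zeros.*

*Proof.* The function $\varphi\alpha\beta$ is Lipschitz, so it is at most $C\sqrt Q$ on the $(n+2)$-neighbourhood of $I$. Also $\max(\alpha,\beta)\ge\varphi$. So wherever $\varphi\ge e^{-n/20}$ in this neighbourhood, we have $\min(\alpha,\beta)\le\varphi/2$, that is, $|z_x|\ge\frac12$. Moving in the direction in which $|z|$ decreases proves (a), because $|z|\le\log(2/\varphi)$.

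For (b), consider consecutive zeros at distance $d\le n$, one of them in $I$. Label them $x,y$ so that $u_x(x)>0>u_x(y)$. By the above, $u(t_n,y-1)-u(t_n,y+1)\ge\frac38$.

Put $\tau=(d+2)/2$. Near $y$, the Lipschitz functions $u(t_n-\tau,\cdot)$ and $u(t_n,\cdot)$ differ by at most $\sqrt{nQ}$ in $L^2$, so they are uniformly close. Hence $\int_{y-1}^{y+1}\alpha(t_n-\tau,\cdot)\ge\frac14$.

By (3.1) and (3.2), $\alpha_t\ge\alpha_{xx}-\alpha$. Therefore, for $|x'-x|\le1$,

$$\alpha(t_n,x')\ge\frac c{\sqrt\tau}\exp\Big(-\tau-\frac{(d+2)^2}{4\tau}\Big)\ge\frac{c\,e^{-d}}{\sqrt n}.$$

At these points $\varphi\beta\ge\frac18$. So $Q\ge e^{-d}/n$. ∎

Put $t_0=2t_{n_0}$ and $u^\pm=u^{\pm\eta}$. Let $X_n$ be the zero set of $u(t_n,\cdot)$.

**Proposition 3.4.** *With probability $1-O(L^{-2})$, the following hold for all integers $n_1\le m\le n\le L$.*

**(G1)** *The points of $X_n$ are at least $n-r$ apart. At time $t_n$, we have $|u|\ge1-\delta$ at distance at least $r$ from $X_n$, and $|u_x|\ge\frac16$ wherever $|u|\le\frac12$.*

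**(G2)** *Every point of $X_n$ is within $r$ of $X_m$.*

**(G3)** *We have $0\le u^+-u^-\le\delta$ everywhere at the times $t_0$ and $t_n$.*

*Proof.* By Markov's inequality, each of the following bounds fails with probability $O(L^{-3})$ for a given $n$:

$$\int Q_n(t_n,\cdot)\le L^7e^{-n},\qquad\int w(t_n-1,\cdot)\le L^9,\qquad\int(u^+-u^-)(t_n,\cdot)\le L^{-10}.$$

Here we used Lemma 3.2, (3.4) and (3.3) respectively. The third estimate also applies at $t_0$.

The first bound gives (G1), by Lemma 3.3 and $r\gg\log L$. The second gives $\sup w(t_n,\cdot)\le CL^9$ by the heat kernel bound, and then (G2) follows from Lemmas 3.1 and 3.3(a). The third gives (G3), because $u^+-u^-$ is nonnegative and Lipschitz. ∎

Write $\mathcal G$ for the event that (G1)–(G3) hold.

### 3.4 Long domains persist

Write $\mathcal N[V]=V_t-V_{xx}-f(V)$. The comparison functions here and in Lemma 4.1 are of Fife–McLeod type [FM].

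**Lemma 3.5.** *There are constants $\theta_0,C_0$ with the following property. Let $v$ be a solution with $v(0,\cdot)\ge1-\theta$ on $[a,b]$. Suppose that $q_0:=C_0\theta^{-2}e^{-(b-a)}\le\theta\le\theta_0$. Then for $x\in[a,b]$ and $t\le1/q_0$,*

$$v(t,x)\ge1-C\theta^{-1}e^{-\min(x-a,\,b-x)}-\theta e^{-t/2}-q_0 .$$

*Proof.* Let $q=\theta e^{-t/2}+q_0$. Define $s(t)$ by $s'=3q$ and $s(0)=\log(2/\theta)$, so that $s\le s(0)+4$. Put

$$H_1=H(x-a-s),\qquad H_2=H(b-x-s),\qquad V=H_1+H_2-1.$$

Initially $V-q\le v$. We have $f'(V)\le-1+3\varphi(H_1)+3\varphi(H_2)$, and

$$|f(H_1)+f(H_2)-f(V)|\le C(1-H_1)(1-H_2)\le C\theta^{-2}e^{-(b-a)}.$$

Hence $\mathcal N[V-q]\le-q'-q+Cq^2+C\theta^{-2}e^{-(b-a)}$. This is nonpositive if $\theta_0$ is small and $C_0$ is large. So $v\ge V-q$. ∎

Taking $\theta=4\delta$ gives the form we mostly use.

> **(P)** Suppose $|v(s,\cdot)|\ge1-4\delta$ on an interval of length at least $n+r$. Then $|v|\ge1-5\delta$, with the same sign, during $[s,s+e^{n+2}]$ on that interval shortened by $r$ at each end.

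## 4. Locality

At time $t$, the elementary bound on the range of dependence is of order $t$. We now reduce it to $(\log t)^{1+o(1)}$.

### 4.1 Long domains block influence

Let $m<n$ belong to $\{0\}\cup\{n_1,\dots,L\}$. An *$(m,n)$-barrier* is an interval of length $n+10r$ on which $|u(t_m,\cdot)|\ge1-\delta$. On $\mathcal G$, if $m\ge n_1$, every interval of length $n+12r$ that is free of $X_m$ contains one.

A *rightward screen up to $n$* is a sequence of $(m_{j-1},m_j)$-barriers, with $0=m_0<\dots<m_k=n$, whose left ends increase by at least $2r$ at each step. A *leftward screen* is the mirror image. A screen up to $n$ can be truncated to any smaller index.

**Lemma 4.1.** *Assume $\mathcal G$. Suppose $[x_1,y_1]$ contains a rightward screen up to $n$, and $[y_2,x_2]$ contains a leftward screen up to $n$, where $y_1\le y_2$. Let $v$ be any solution whose initial data agree with those of $u$ on $[x_1-3t_0,x_2+3t_0]$. Then $|v-u|\le2\delta$ on $[y_1,y_2]$ at time $t_n$.*

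*Proof.* Since $f'\le\frac12$, comparison with $e^{2t\pm x}$ gives

$$|v-u|(t_0,x)\le2e^{-t_0}\big(e^{-(x-x_1)}+e^{-(x_2-x)}\big).\tag{4.1}$$

Call an $(m,m')$-barrier *active* during $[t_m,t_{m'}]$. Let $a(t)$ and $b(t)$ be the points at distance $2r$ inside the outer ends of the two active barriers. With $k=1-1/L$, put

$$q=L^{-2}\big(e^{-k(x-a(t))}+e^{-k(b(t)-x)}\big),\qquad\kappa(t)=c_0\eta-e^{-r}\log t.$$

Here $c_0$ is a small constant, and $\kappa>0$ for $t\le t_L$. With $z^\pm=H^{-1}(u^\pm)$, we claim that for $t_0\le t\le t_n$,

$$H(z^-+\kappa)-q\le v\le H(z^+-\kappa)+q\quad\text{on }[a(t),b(t)].\tag{4.2}$$

By (G3), at a time $t_m$ this implies $|v-u|\le2\delta$ on $[a+r,b-r]$. So (4.2) proves the lemma. We establish it by induction over the times at which a barrier changes. The two bounds are symmetric, and we write out the upper one.

For any function $\kappa(t)\ge0$, (3.1) and (3.2) show that $T=H(z^+-\kappa)$ satisfies

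$$\mathcal N[T]=\varphi(T)\big[-\kappa'+(u^+-T)(1-(z_x^+)^2)\big]\ge-\kappa'\varphi(T).\tag{4.3}$$

At time $1$ we have $u^+-u\ge c\eta$. So (4.3) with constant $\kappa$ gives $u\le H(z^+-c_0\eta)$ for all $t\ge1$. Together with (4.1), this proves (4.2) at $t_0$. When a barrier changes, $[a,b]$ shrinks and $q$ increases, so (4.2) is preserved.

Suppose the barrier $[y,y+m'+10r]$ of the rightward screen has just become active. On $[y+r,y+m'+10r]$, the functions $v$ and $u^\pm$ are within $2\delta$ of $u$. For $v$, this follows from (4.1), or from the induction hypothesis and the $2r$ advance of the barriers. By (P), as long as the barrier is active, $v$ and $u^\pm$ stay within $5\delta$ of the same value $\pm1$ on its *core* $[a,a+m'+7r]$. The same holds at the other end. In particular, $v\le T+q$ at $a$ and at $b$.

From (4.3) and $f'=3\varphi-1$,

$$\mathcal N[T+q]\ge\Big(\frac{e^{-r}}t-3q\Big)\varphi(T)+(1-k^2-2q)\,q .$$

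On the cores, $\varphi(T)\le6\delta$, so the right side is nonnegative because $1-k^2\ge1/L$. Off the cores, $3q\le e^{-r}/t$, because each active barrier has $t\le2e^{m'}$ and $m'\le L$. So the right side is nonnegative there too. Comparison proves (4.2) until the next change of barrier. ∎

### 4.2 Screens are short

Let $\mathcal S(n,R)$ be the event that $\mathcal G$ holds and every interval of length $R$ contains screens up to $n$ in both directions. Say that $R\ge e^{3n_0}$ *suffices for $n$* if $\mathbb P(\mathcal S(n,R))\ge1-1/L$.

The *local copy* $u^{I,R}$ is the solution obtained by setting to zero all coefficients at distance more than $2R$ from the interval $I$. By Lemma 4.1, for $R\ge e^{3n_0}$,

$$|u^{I,R}-u|(t_n,\cdot)\le2\delta\ \text{ on }I,\quad\text{on the event }\mathcal S(n,R).\tag{4.4}$$

Local copies for intervals more than $4R$ apart on the circle are independent. A *cell* is an interval $[jr,(j+1)r)$ with $j\in\mathbb Z$.

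**Lemma 4.2.** *Suppose $R$ suffices for $m\ge n_1$, and let $m\le n\le L$. Given $N$ cells at mutual distances more than $10R$ on the circle, the probability that $\mathcal S(m,R)$ holds and all these cells meet $X_n$ is at most $(Cr/m)^N$.*

*Proof.* For a cell $I$, write $3I$ and $5I$ for its concentric dilates. Let $E_I$ be the event that $|u^{3I,R}(t_m,\cdot)|\le\frac14$ somewhere in $3I$. These events are independent for the given cells.

On $\mathcal S(m,R)$, if $I$ meets $X_n$ then $E_I$ holds, by (G2) and (4.4). On the same event, $E_I$ implies that $5I$ meets $X_m$. By (G1) and stationarity, $\mathbb P(E_I)\le Cr/m+1/L\le C'r/m$. ∎

**Proposition 4.3.** *For each fixed $\varepsilon\in(0,1)$ and all large $L$, the length $L^\varepsilon n$ suffices for $n$, for every $n_1\le n\le L$.*

*Proof.* Each of Steps 1–3 derives a new event $\mathcal S(\cdot,\cdot)$ from $\mathcal G$ and earlier such events, outside an additional event of probability $O(L^{-2})$. The steps are used $O_\varepsilon(\log L)$ times in all. So the total exceptional probability stays below $1/L$. All the lengths that occur are at most $L^{2+o(1)}\ll W$.

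**Step 1: $e^{3n_0}$ suffices for $n_1$.** Let $I$ have length $200r$, and place on it a grid of $O(r/n_0)$ points with spacing at most $n_0/4$. The solution is increasing in the coefficients. By symmetry and Harris's inequality, $u(t_{n_0},\cdot)\ge0$ on the whole grid with probability at least $2^{-Cr/n_0}=e^{-o(n_0)}$.

By Lemma 3.2, Lemma 3.3 applies to $I$ with $n=n_0$ and $Q\le e^{-0.9n_0}$, except with probability $e^{-n_0/20}$. Zeros in $I$ are then simple and at least $n_0/2$ from all other zeros. If both events occur, there is no zero inside $I$, and $u(t_{n_0},\cdot)\ge1-\theta_0$ on $I$ except within $O(1)$ of its ends.

Lemma 3.5 now shows that, with probability at least $e^{-n_0}$, we have $u(t_0,\cdot)\ge1-\delta/3$ on the middle subinterval $I'$ of length $110r$.

By (4.1), the copy $u^{I,2t_0}$ is always within $\delta/3$ of $u$ on $I$ at time $t_0$. So the event that this copy is at least $1-2\delta/3$ on $I'$ has probability at least $e^{-n_0}$, and it makes $I'$ a $(0,n_1)$-barrier.

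An interval of length $e^{3n_0}$ offers $ce^{2n_0}$ independent trials. They all fail with probability at most $\exp(-ce^{n_0})$. A union bound over integer positions completes the step.

**Step 2: if $R\ge n$ suffices for $n\le L/2$, then $R\log^3L$ suffices for $2n$.** By Harris's inequality, $u(t_n,\cdot)\ge0$ at $21$ points with spacing $n/4$ with probability at least $2^{-21}$. Let $I$ be the middle interval of length $4n$. By (G1) and (4.4), we have $u^{I,R}(t_n,\cdot)\ge\frac12$ on $I$ with probability at least $2^{-22}$.

On $\mathcal S(n,R)$, this local event gives an $(n,2n)$-barrier in $I$. An interval of length $R\log^2L$ offers $c\log^2L$ independent trials. So, outside an event of probability $L^{-2}$, every such interval contains a barrier. Append it to a screen up to $n$ in the adjacent interval of length $R$.

**Step 3: a sharper extension.** Let $r^2\le m\le\ell<L$. Suppose that $R$ suffices for $\ell$, and that some $R'\le\ell/100$ suffices for $m$. Put

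$$N=\lceil(\ell/m)\log^2L\rceil,\qquad\ell'=\min(\lfloor3\ell/2\rfloor,L).$$

We show that $R+2\ell(N+3)$ suffices for $\ell'$. We treat rightward screens; the other direction is the same.

Call consecutive points $x_0<\dots<x_N$ of $X_\ell$ a *chain* if their gaps $g_j=x_j-x_{j-1}$ are at most $2\ell$ and satisfy $g_j\ge g_i-20r$ whenever $i<j$.

To count the possible sequences of cells containing a chain, let $d_j$ be the increments of the cell indices. Their running maxima form a nondecreasing sequence bounded by $3\ell/r$, and each $d_j$ is within $22$ of its running maximum. By Lemma 4.2, the probability that $\mathcal S(m,R')$ holds and a chain exists is at most

$$W\,23^N\binom{N+\lceil3\ell/r\rceil}N\Big(\frac{Cr}m\Big)^N\le W\Big(\frac{Cr}m+\frac{C\ell}{Nm}\Big)^N\le L^{-2}.$$

Assume there is no chain, and consider an interval of length $2\ell(N+3)$. It is enough to find barriers in it that lead from index $\ell$ to index $\ell'$. If it has a subinterval of length $2\ell$ free of $X_\ell$, one barrier does this.

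Otherwise it contains consecutive zeros $x_0<\dots<x_{N+1}$ with gaps at most $2\ell$. There are then $i<j\le N$ with $g_j<g_i-20r$. Put $n=\lfloor g_i\rfloor-12r\ge g_j+7r>\ell$. If $n\ge\ell'$, the $i$th gap contains an $(\ell,\ell')$-barrier and we are done. If not, it contains an $(\ell,n)$-barrier starting at $x_{i-1}+r$.

In the latter case, the points of $X_n$ are at least $n-r>g_j+2r$ apart. So one of $x_{j-1},x_j$ has no point of $X_n$ within distance $r$. By (G2), $X_n$ misses one of the intervals

$$(x_{j-2}+r,\ x_j-r),\qquad(x_{j-1}+r,\ x_{j+1}-r).$$

Each has length at least $2\ell-4r$. Since $\ell\ge100r$, we obtain an $(n,\ell')$-barrier starting at $x_{j-2}+3r$ or at $x_{j-1}+3r$. It starts at least $2r$ after the first barrier, as required.

**Step 4: iteration.** Let $n_*=\lceil\exp((\log L)^{4/5})\rceil$. By Steps 1 and 2, a length $L^{o(1)}$ suffices for $n_*$, and the length $e^{4n_0}\le n_*/100$ suffices for $r^2$.

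Apply Step 3 with $m=r^2$ along a geometric sequence of values $\ell\ge n_*$. This proves the following statement for $A=2$:

$$\text{for some }K=L^{o(1)},\ \text{the length }Kn^A\text{ suffices for }n,\text{ for all }n_1\le n\le L.\tag{4.5}$$

Suppose (4.5) holds for some $A\in(1,2]$. For $\ell\ge\ell_*:=\lceil100Kr^4\rceil$, apply Step 3 with $m=\lfloor(\ell/(100K))^{1/A}\rfloor$. The added length is $L^{o(1)}\ell^{2-1/A}$. The starting length, $K\ell_*^A$, is $L^{o(1)}$. Summing along a geometric sequence gives (4.5) with $2-1/A$ in place of $A$.

The successive exponents are $2,\frac32,\frac43,\dots$. A finite number of iterations, depending only on $\varepsilon$, proves the proposition. ∎

## 5. Proof of Theorem 1

Write $v$ for the solution on the line in Theorem 1. As before, $u$ is its periodic version. Given a large $t$, put $L=\lfloor\log t\rfloor-1$, so that $t_L\le t\le e^{L+2}$. Set

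$$m=\lfloor L^{0.9}\rfloor,\qquad\ell=\lfloor L^{0.95}\rfloor,\qquad\Omega=[-L\log L,\ L\log L].$$

By Proposition 4.3, the events $\mathcal S(m,L^{0.91})$, $\mathcal S(\ell,L^{0.96})$ and $\mathcal S(L,L^{1.01})$ all hold with probability tending to $1$. We work on their intersection.

**Step 1: there are no near-ties.** With probability tending to $1$, the set $X_\ell\cap2\Omega$ contains

- no triple $x<y<z$ with $|x-2y+z|\le100r$;
- no pair $x<y$ with $|y-x-L|\le100r$.

Indeed, the points of $X_\ell$ are at least $\ell-r\gg L^{0.91}$ apart, so Lemma 4.2 applies to their cells. The two probabilities are at most

$$C(|\Omega|/r)^2(r/m)^3=L^{-0.7+o(1)}\qquad\text{and}\qquad C(|\Omega|/r)(r/m)^2=L^{-0.8+o(1)}.$$

Assume from now on that there are no such triples or pairs. Then any two distinct pairs in $X_\ell\cap2\Omega$ that share a point have lengths differing by more than $100r$.

**Step 2: from $t_\ell$ to $t_L$, the equation follows the reduced model.** For $\ell\le n\le L$, let $P_n$ be the set of points of $X_\ell$ within $r$ of $X_n$. By (G1) and (G2), $P_n$ corresponds bijectively to $X_n$, decreases with $n$, and has gaps at least $n-3r$.

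Call a gap of $P_n$ *long* if it is at least $n+10r$, and *short* otherwise. By (P), the sign of $u$ in the interior of a long gap persists until $t_{n+1}$. So a point between two long gaps belongs to $P_{n+1}$.

By Step 1, no two short gaps in $2\Omega$ are adjacent. A short gap near $\Omega$ therefore lies between two long gaps of the same sign. Since the zeros at time $t_{n+1}$ are simple, its two ends either both belong to $P_{n+1}$ or both disappear.

Match the points that disappear together in this way. A pair that disappears at step $n$ has length in $[n-3r,n+10r)$. Let $Y$ consist of the points of $X_\ell\cap\Omega$ and their partners. We claim that this matching of $Y$ is that of the reduced model at time $L$.

Every matched pair has length less than $L+10r$, and hence less than $L-100r$ by Step 1. Suppose there is an unstable pair, of length $d$. Then $d<L-100r$, and each of its points is either unmatched or matched at distance more than $d+100r$. So both points belong to $P_n$ for $n=\lceil d\rceil+5r\in[\ell,L]$. This contradicts the lower bound $n-3r$ on the gaps of $P_n$.

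Thus $S_L(Y)=P_L\cap Y$. By Step 1, the matching remains stable if each point of $Y$ is moved by at most $2$.

**Step 3: application of Theorem 2.** For $k\in\mathbb Z$, form the local copy with $I=\{k\}$ and $R=L^{0.96}$, using the original i.i.d. coefficients on the line. On $[k,k+1)$, let $\sigma$ be the sign of this copy at $(t_\ell,k)$. If that value is zero, use the sign of $\xi_k$.

The rescaled configuration $\sigma(L\,\cdot)$ is $\varepsilon$-local, with $\varepsilon=\lceil5L^{0.96}\rceil/L\to0$. By Theorem 2, the time-$L$ survivors of $\sigma$, divided by $L$, converge in law to $\Pi$.

By (4.4) and (G1), the walls of $\sigma$ in a neighbourhood of $2\Omega$ correspond one-to-one to the points of $X_\ell$, with displacement at most $2$.

Fix $K$. By Lemma 2.2, with probability tending to $1$, $\sigma$ has time-$L$ bridges in $\frac12\Omega$ on both sides of $[-2KL,2KL]$. By (S1) and Step 2, its survivors between these bridges correspond exactly to the points of $P_L$, and hence to those of $X_L$, with displacement at most $r+2=o(L)$. Therefore

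$$X_L/L\Longrightarrow\Pi .$$

**Step 4: return to the line and to time $t$.** By Lemma 4.1, $|v-u|\le2\delta$ on $2\Omega$ at time $t_L$. Second derivatives are bounded, so the two functions are also $C^1$-close there. By (G1), $v(t_L,\cdot)$ has exactly one zero near each point of $X_L\cap\Omega$.

By (G1) and Step 1, the gaps of $X_L$ that meet $\Omega$ exceed $L+90r$. So (P) shows that, throughout $[t_L,t]$, we have $|v|\ge1-5\delta$ at all points of $\Omega$ at distance at least $2r$ from $X_L$. By the Sturm property, each of the remaining intervals of length $4r$ inside $\Omega$ contains exactly one zero of $v(t,\cdot)$, and the sign changes across it.

Since $r=o(L)$ and $L/\log t\to1$, the rescaled zero set converges to $\Pi$, and $U_t$ converges jointly with it to an alternating sign function. The symmetry $v\mapsto-v$ fixes the zero set, so the overall sign is fair and independent of $\Pi$. This proves the first assertion.

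The convergence to $\pm1$ is uniform away from the zeros, and $\Pi$ almost surely avoids any fixed point. So for $x\ge0$, the two-point function converges to $\Gamma(x)=\mathbb E(-1)^{|\Pi\cap(0,x]|}$. With $G=\tanh(E_1/2)$, the renewal structure gives

$$\int_0^\infty e^{-sx}\Gamma(x)\,dx=\frac1s-\frac{e^{-\gamma}}{s^2}\,\frac{1-G(s)}{1+G(s)}=\frac1s-\frac{e^{-\gamma}e^{-E_1(s)}}{s^2}.$$

The Dickman function has Laplace transform $e^{-E_1(s)}/s$ and integral $e^\gamma$. Hence $\Gamma(x)=e^{-\gamma}\int_x^\infty\varrho$. The case $x<0$ is the same. ∎
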